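# Instability of Rayleigh-stable Taylor–Couette flows, including quasi-Keplerian flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Rayleigh's criterion does not imply stability for the viscous flow between rotating cylinders. With the inner cylinder at rest, the flow is linearly unstable at all sufficiently large Reynolds numbers, for every radius ratio. In a wide gap the same holds whenever $0<\Omega_1/\Omega_2<3$, rigid rotation excepted. This range contains an explicit open set of quasi-Keplerian flows, which have generally been regarded as linearly stable. The instability is nonlinear as well, persists under a weak axial through-flow, and gives rise to exact helical waves. We use the full incompressible Navier–Stokes equations with no-slip walls, and no computer assistance.

## 1. Introduction

A homogeneous incompressible fluid of viscosity $\nu$ fills the gap between two infinite cylinders, $r=1$ and $r=R=1/\eta$. They rotate with angular velocities $\Omega_1$ and $\Omega_2>0$. The Couette–Poiseuille flow is

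$$U=r\Omega(r)e_\theta+W(r)e_z,\qquad W=\varepsilon_1(r^2-1)+\varepsilon_2\log r,$$

where $\Omega$ is the linear combination of $1$ and $r^{-2}$ with $\Omega(1)=\Omega_1$ and $\Omega(R)=\Omega_2$. It is a steady Navier–Stokes solution for every $\nu$. The axial part is driven by a pressure gradient or by sliding of the outer wall, and $\varepsilon=0$ gives circular Couette flow. We fix $U$ and let $\nu\to0$.

Put $\rho=\Omega_1/\Omega_2$. Rayleigh's stability criterion, that $(r^2\Omega)^2$ increase outwards, holds for $0\le\rho<\eta^{-2}$. The flow is called *cyclonic* if $0\le\rho<1$ and *quasi-Keplerian* if $1<\rho<\eta^{-2}$.

### Previous results

Synge [15] proved that Rayleigh-stable Couette flow is stable to axisymmetric modes for every $\nu$. The rigorous theory of instability has accordingly been developed where Rayleigh's criterion fails, from Velte [16] and Yudovich [18] to recent work such as [1]. Ma and Wang [14], in their axisymmetric study of propagating vortices in Couette–Poiseuille flow, take its failure as a necessary condition for instability. For spiral flows with one cylinder at rest, steady perturbations are excluded for small data in [2].

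In the cyclonic regime, Deguchi [3] discovered numerically a non-axisymmetric instability at high Reynolds number. Deguchi and Dong [4] explained it by formal matched asymptotics as an analogue of Tollmien–Schlichting waves. We know of no proof. Rigorous Tollmien–Schlichting theory, as in [7, 13], treats parallel flows.

Quasi-Keplerian flows are the laboratory model for accretion discs. Apart from end effects, experiments find them stable up to Reynolds numbers of order $10^6$; see the review of Ji and Goodman [11]. The known linear instabilities use additional physics, such as magnetic fields, compressibility or buoyancy [11, 17]. Ji and Goodman ask: "Most ambitiously, can the nonlinear hydrodynamic stability of quasi-keplerian flows be proven mathematically?"

### New results

Consider solutions of the linearised equations that vanish on the walls and are proportional to $e^{i(m\theta+kz-\omega t)}$.

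**Theorem 1.** *Assume one of the following.*

*(a) $0<\rho<3$, $\rho\ne1$, and $\eta\le\sqrt{3-\rho}\,/250$.*

*(b) $\eta\in(0,1)$ is arbitrary and $0\le\rho<\rho_0(\eta)$, for a certain $\rho_0(\eta)>0$.*

*Let $\varepsilon=0$, or let $|\varepsilon|$ be sufficiently small, depending on $\rho$ and $\eta$. Then there are $\nu_0,k_0,\sigma_0>0$ such that for every $\nu\in(0,\nu_0)$ the flow has a growing mode with $|m|=1$ and $k=k_\nu$. As $\nu\to0$,*

$$k_\nu\to k_0,\qquad \operatorname{Re}\omega/m\to\Omega_1,\qquad \operatorname{Im}\omega=(\sigma_0+o(1))\,\nu^{1/3}.$$

For example, if $\eta\le1/250$, then among all flows with $0\le\Omega_1\le2\Omega_2$ only rigid rotation remains stable as $\nu\to0$.

**Corollary 2.** *Take a flow as in Theorem 1, a viscosity $\nu_1<\nu_0$, and $k=k_{\nu_1}$.*

*(i) At viscosity $\nu_1$ the flow is nonlinearly (Lyapunov) unstable to perturbations of axial period $2\pi/k$.*

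*(ii) At some viscosity $\nu_*>\nu_1$, exact Navier–Stokes solutions $U+\mathbf u(r,m\theta+kz-\omega t)$, with $\omega$ real and $\mathbf u\ne0$, bifurcate from $U$. If $\varepsilon=0$, they carry a torque strictly larger in magnitude than the laminar one.*

To our knowledge, Theorem 1 is the first proof of instability for any Rayleigh-stable Couette flow, and the quasi-Keplerian instability has not been reported even numerically. It shows that the stability theorem asked for in [11] is false for the quasi-Keplerian class as a whole, already for an incompressible fluid of constant density.

The theorem gives no value for $\nu_0$. It does not cover $\rho\ge3$, and the range in (a) does not contain the Keplerian ratio $\rho=\eta^{-3/2}$. The mechanism needs a no-slip inner wall.

### The mechanism

In a wide gap most of the fluid rotates almost rigidly. It supports inertial waves with $|m|=1$ and any pattern speed between $-\Omega_2$ and $3\Omega_2$. If $\rho<3$, a wave with $k$ of order $\eta$ can be tuned to co-rotate with the inner cylinder.

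The critical layer of this wave merges with the viscous layer on that cylinder. The Richardson number there is of order $\eta^2$, too small for rotation to suppress Tollmien–Schlichting amplification. The picture of an inviscid vortex coupled to a viscous wall layer is that of [4]. The point here is that a wide gap makes it work for either sign of the shear.

Section 2 states an instability criterion, which is proved in Sections 3 and 4. Section 5 verifies its hypotheses, and Section 6 proves Corollary 2.

## 2. An instability criterion

Write

$$Z=2\Omega+r\Omega',\quad \gamma=m\Omega+kW-\omega,\quad N=m^2+k^2r^2,\quad \Delta=\partial_r^2+r^{-1}\partial_r-N/r^2.$$

The linearised equations for the velocity $(u,v,w)$ and pressure $p$ are

$$\begin{aligned}
i\gamma u-2\Omega v+p'&=\nu(\Delta u-u/r^2-2imv/r^2),\\
i\gamma v+Zu+imp/r&=\nu(\Delta v-v/r^2+2imu/r^2),\\
i\gamma w+W'u+ikp&=\nu\Delta w,\\
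(ru)'+i(mv+krw)&=0,
\end{aligned}\tag{2.1}$$

with $u=v=w=0$ at $r=1,R$.

Set $u=-i\psi/r$, $X=(\psi,p)^T$ and $V=(v,w)^T$. By incompressibility, $\Delta u-u/r^2=-i(mv/r+kw)'-Nu/r^2$. Hence (2.1) is equivalent to the sixth-order system

$$X'=\mathsf PV-\frac\gamma r\mathsf EX+\nu\mathcal R_1,\qquad
\nu V''=i(\gamma V-\mathsf CX)+\nu\mathcal R_2.\tag{2.2}$$

Here $\mathcal R_1,\mathcal R_2$ are linear in $(X,V,V')$, with smooth coefficients independent of $\nu$ and $\omega$, and

$$\mathsf P=\begin{pmatrix}m&kr\\2\Omega&0\end{pmatrix},\qquad
\mathsf C=\frac1r\begin{pmatrix}Z&-m\\W'&-kr\end{pmatrix},\qquad
\mathsf E=\begin{pmatrix}0&0\\1&0\end{pmatrix}.$$

For $\nu=0$ the system reduces to $X'=\mathsf L_\gamma X$, where

$$\mathsf L_\gamma=\frac{\mathsf M}\gamma-\frac\gamma r\mathsf E,\qquad
\mathsf M=\mathsf{PC}=\frac1r\begin{pmatrix}mZ+krW'&-N\\2\Omega Z&-2m\Omega\end{pmatrix},\qquad \operatorname{tr}\mathsf M=\gamma'.$$

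A wave co-rotating with the inner wall has $\gamma=g:=m(\Omega-\Omega_1)+kW$. We assume

$$g>0\ \text{ on }(1,R],\qquad g_1:=g'(1)>0.\tag{2.3}$$

Put $y=r-1$ and $N_1=N(1)$. The real system $X'=\mathsf L_gX$ has a regular singular point at $y=0$, with residue $\mathsf S=\mathsf M(1)/g_1$. The residue has trace $1$, and its determinant is the Richardson number

$$J=2k\Omega_1\big(kZ-mW'(1)\big)/g_1^2 .$$

For $J<1/4$, write $J=s(1-s)$ with $s<1/2$. Let $e_+$ and $e_-$ be eigenvectors of $\mathsf S$ for the eigenvalues $1-s$ and $s$. Since $\mathsf S_{12}=-N_1/g_1\neq0$, we may take both with first component $1$.

The Frobenius solution with the larger exponent,

$$X_+=(\psi_+,p_+)^T=y^{1-s}\big(e_++O(y)\big),$$

depends analytically on $k$ and on the parameters of the flow. Define

$$D(k)=\psi_+\big|_{r=R}.$$

If $\Omega_1=0$, then $s=0$ for every $k$ and $e_+=(1,0)^T$. Moreover $p_+=O(y^2)$, and the second row of $\mathsf M$ is $O(y)$. In this case we also define

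$$b=N_1g_1\int_1^R\det\Big(\Big(\frac{\mathsf M}{g^2}+\frac{\mathsf E}r\Big)X_+,\;X_+\Big)\frac{dr}g .\tag{2.4}$$

The integrand is bounded. If $\Omega_1\ne0$ we set $b=0$.

**Theorem 3.** *Fix $m$. Suppose that (2.3) holds at $k=k_0$, that $D$ changes sign at $k_0$, and that at $k_0$ either*

*(I) $0<J\le1/1210$, or*

*(II) $\Omega_1=0$ and $b<1$.*

*Then there is $c_0$ with $\operatorname{Im}c_0>0$ such that, for all small $\nu$ and suitable real $k_\nu\to k_0$, problem (2.1) has an eigenvalue*

$$\omega=m\Omega_1+g_1^{2/3}\nu^{1/3}\big(c_0+o(1)\big).$$

In both cases $0\le s\le1/1200$ at $k_0$. For $k$ near $k_0$, Frobenius theory gives a second real solution, continuous in $k$:

$$X_-=(\psi_-,p_-)^T=y^s\big(e_-+O(y|\log y|)\big)\qquad(y\to0).$$

Since $\operatorname{tr}\mathsf L_g=g'/g$, Liouville's formula gives

$$\det(X_+,X_-)=(1-2s)\,g/N_1.\tag{2.5}$$

## 3. The wall layer

Near the inner wall, (2.2) will split into two third-order equations. An analogous factorisation for stratified flow at Prandtl number one goes back to Koppel [12]; see also [6].

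We use generalised Airy functions, as in [5]:

$$A_p(\zeta)=\frac1{2\pi i}\int_{1-i\infty}^{1+i\infty}t^pe^{t^3/3-\zeta t}\,dt\qquad(p\in\mathbb R).$$

They are entire, and

$$A_p'=-A_{p+1},\qquad A_{p+2}-\zeta A_p+pA_{p-1}=0.\tag{3.1}$$

For $|\arg\zeta|<\pi$, move the line of integration through $\zeta^{1/2}$. Substituting $t=\zeta^{1/2}(1+\varkappa x)$ with $\varkappa=i\zeta^{-3/4}$ gives

$$A_p=\frac{\zeta^{p/2-1/4}e^{-\frac23\zeta^{3/2}}}{2\sqrt\pi}\,h_p,\qquad
h_p=\frac1{\sqrt\pi}\int_{\zeta^{1/4}\mathbb R}(1+\varkappa x)^pe^{-x^2-\varkappa x^3/3}\,dx.\tag{3.2}$$

On this line $\varkappa x^3$ is purely imaginary. By dominated convergence, $h_p\to1$ as $\zeta\to\infty$ in $|\arg\zeta|\le5\pi/6$.

For $\operatorname{Im}c\ge0$, put $\zeta_c=ce^{-5\pi i/6}$ and

$$F_\alpha(c)=e^{-i\pi\alpha/6}\frac{A_\alpha(\zeta_c)}{A_{-\alpha}(\zeta_c)},\qquad
\mathcal F_s=\frac{F_{1-s}}{F_s}.$$

**Lemma 4.** *Let $0\le\alpha\le1$ and $A_{\pm\alpha}(\zeta_c)\ne0$. Suppose that*

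$$f'''=i(Y-c)f'-i\alpha f\quad(Y\ge0),\qquad f'(0)=0,$$

*that $f'$ is bounded, that $f''$ grows at most polynomially, and that $f/Y^\alpha\to\ell$ as $Y\to\infty$. Then $f(0)=\ell F_\alpha(c)$. If $\ell=0$, then $f\equiv0$.*

*Proof.* Use the variable $\zeta=e^{i\pi/6}(Y-c)$, and denote $d/d\zeta$ by a dot. The wall is at $\zeta=\zeta_c$, and the equation becomes $\dddot f-\zeta\dot f+\alpha f=0$. By (3.1), the left side of

$$A_\alpha\ddot f+A_{\alpha+1}\dot f-\alpha A_{\alpha-1}f=0\tag{3.3}$$

is constant. It tends to zero as $Y\to\infty$, so (3.3) holds.

By (3.1), the function $A_{-1-\alpha}$ solves the same third-order equation. It decays, so it also satisfies (3.3). By Abel's formula, its Wronskian with $f$ is a constant multiple of $A_\alpha$:

$$\dot fA_{-1-\alpha}+fA_{-\alpha}=\mathrm{const}\cdot A_\alpha .$$

Letting $Y\to\infty$ and using (3.2) shows that the constant is $\ell e^{-i\pi\alpha/6}$. Evaluation at $Y=0$ gives the first claim.

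If $\ell=0$, then $f(0)=f'(0)=0$, and (3.3) gives $f''(0)=0$. Hence $f\equiv0$. ∎

The next lemma is the source of the instability.

**Lemma 5.** *Let either $0<s\le1/1200$ and $b=0$, or $s=0$ and $b<1$. Then $\mathcal F_s(c)+bc$ is not constant. There are $\lambda\in\mathbb R$ and $c_0$ with $\operatorname{Im}c_0>0$ such that $A_{\pm s}$ and $A_{\pm(1-s)}$ do not vanish at $\zeta_{c_0}$, and*

$$\mathcal F_s(c_0)+bc_0+\lambda=0.$$

*Proof.* Remove from the open upper half-plane the discrete set of $c$ for which one of the four functions vanishes at $\zeta_c$. What remains is connected. It therefore suffices to show that $\operatorname{Im}(\mathcal F_s+bc)$ takes both signs there.

By (3.2), for $0\le\arg c\le\pi$,

$$\mathcal F_s(c)=(ce^{-i\pi})^{1-2s}H,\qquad H=\frac{h_{1-s}\,h_{-s}}{h_{s-1}\,h_s}.\tag{3.4}$$

As $c\to i\infty$ we have $H\to1$, so the imaginary part of $\mathcal F_s+bc$ is eventually negative.

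We show that it is positive at the real point $c=100^{2/3}$, and hence at nearby points. There

$$\varkappa=-\tfrac1{10}e^{i\pi/8},\qquad \zeta_c^{-3/2}=-\varkappa^2=-\tfrac1{100}e^{i\pi/4}.$$

Let $|p|\le1$ and $\vartheta=5\pi/24$. Deform the contour in (3.2) into the segment $[-4,4]$ and the two rays $x=\pm(4+\sigma e^{-i\vartheta})$, $\sigma\ge0$. In the $t$-plane these rays are vertical, with

$$\frac{\operatorname{Re}t}{|\zeta_c|^{1/2}}=\operatorname{Re}\big[(1\pm4\varkappa)e^{-2i\vartheta}\big]\ge\cos\frac{5\pi}{12}-0.4\cos\frac{7\pi}{24}>0.015 .$$

So the contour stays in $\operatorname{Re}t>0$, and $|1+\varkappa x|^p\le70e^{\sigma/10}$ on the rays. Also on the rays,

$$x^2+\tfrac13\varkappa x^3=16\pm\tfrac{64}3\varkappa+(8\pm16\varkappa)e^{-i\vartheta}\sigma+(1\pm4\varkappa)e^{-2i\vartheta}\sigma^2\pm\tfrac i{30}\sigma^3,$$

whose real part is at least $13.8+4.7\sigma$. The two rays therefore contribute less than $2\cdot10^{-5}$ to $h_p$.

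On the segment, expand $(1+\varkappa x)^pe^{-\varkappa x^3/3}$ in powers of $\varkappa$. Since $|\binom pj|\le1$, the coefficient of $\varkappa^n$ is at most $|x|^ne^{x^2/3}$ in modulus. It is odd in $x$ when $n$ is odd, so those terms integrate to zero. The even terms with $n\ge4$ contribute at most

$$\frac{10^{-4}}{1-0.16}\cdot\frac1{\sqrt\pi}\int_{\mathbb R} x^4e^{-2x^2/3}dx<2.5\cdot10^{-4}.$$

The coefficient of $\varkappa^2$ is $\frac{p(p-1)}2x^2-\frac p3x^4+\frac1{18}x^6$. Extending the integrals of the terms $n=0,2$ to $\mathbb R$ costs less than $10^{-6}$. Thus

$$|h_p-1-a_p\zeta_c^{-3/2}|<3\cdot10^{-4},\qquad a_p=\frac{p(2-p)}4-\frac5{48}.$$

As $|a_p|<0.86$, it follows that $h_p\neq0$ and $|\log h_p-a_p\zeta_c^{-3/2}|<3.5\cdot10^{-4}$. Since $a_p-a_{-p}=p$, we obtain

$$|\log H-(1-2s)\zeta_c^{-3/2}|<0.0014,\qquad\text{so}\qquad -0.0085<\arg H<-0.0056 .$$

Finally, $2\pi s<0.0053$. By (3.4), $\arg\mathcal F_s=-\pi+2\pi s+\arg H$ lies in $(-\pi-0.01,-\pi)$. Hence $\operatorname{Im}\mathcal F_s>0$, while $bc$ is real. ∎

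## 4. Proof of Theorem 3

Take $c_0$ and $\lambda$ from Lemma 5, applied with the values of $s$ and $b$ at $k_0$. Let $\mathbb D$ be a closed disc about $c_0$ in the open upper half-plane, on which the four Airy functions have no zeros. Regard all functions as functions of $y\in[0,d]$, where $d=R-1$, and put

$$\delta=(\nu/g_1)^{1/3},\qquad \omega=m\Omega_1+g_1\delta c\quad(c\in\mathbb D),\qquad \langle y\rangle=y+\delta .$$

Then $\gamma=g-g_1\delta c$. By (2.3) and $\operatorname{Im}c>0$, the modulus $|\gamma|$ is comparable to $\langle y\rangle$. All constants below are uniform for small $\nu$, for $c\in\mathbb D$, and for $k$ near $k_0$.

**Choice of $k$.** Consider the real inviscid solution

$$\Phi=X_++\lambda\delta^{1-2s}X_- .$$

Since $D$ changes sign at $k_0$, the intermediate value theorem gives $k_\nu\to k_0$ for which the first component of $\Phi$ vanishes at $y=d$. From now on $k=k_\nu$. The quantities $s,e_\pm,X_\pm$ are evaluated at $k_\nu$ before a limit is taken, and at $k_0$ afterwards. Note that $|\Phi|\le Cy^{1-s}$ for $y\ge\delta$.

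Let $\mathcal N(\nu,c)$ be the space of solutions of (2.2) that satisfy five of the six boundary conditions:

$$V(0)=V(d)=0,\qquad\psi(d)=0.$$

It has dimension at least one. We normalise its nonzero elements by

$$\max_{[0,d]}\,|X|/\langle y\rangle^{1-s}=1,\tag{4.1}$$

and find their limits as $\nu\to0$.

**Step 1: the tangential velocity.** With $h(y)=\delta^{3/2}\langle y\rangle^{-1/2}$, we claim that

$$|V|+h|V'|\le C\langle y\rangle^{-s}.\tag{4.2}$$

Otherwise $M=\max\langle y\rangle^s(|V|+h|V'|)$ tends to infinity along a sequence with $\nu\to0$ and $c$ convergent. Let the maximum be attained at $y_*$. After passing to a subsequence there are two cases. In each, the second equation in (2.2) bounds the second derivative of the rescaled function locally, so a further subsequence converges in $C^1_{\rm loc}$. The terms $\mathsf CX$ and $\nu\mathcal R_2$ disappear in the limit, because $M\to\infty$ and $h\to0$.

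*Case 1: $y_*/\delta$ is bounded.* Then $\delta^sV(\delta Y)/M$ converges to a nonzero bounded solution of

$$\tilde V''=i(Y-c)\tilde V\quad(Y\ge0),\qquad\tilde V(0)=0.$$

Bounded solutions of this Airy equation decay exponentially. Multiplying by the complex conjugate, integrating and taking real parts gives $\int(|\tilde V'|^2+\operatorname{Im}c\,|\tilde V|^2)=0$. This is a contradiction.

*Case 2: $y_*/\delta\to\infty$.* Then $h(y_*)/y_*\to0$. The functions $\langle y_*\rangle^sV(y_*+h(y_*)t)/M$ converge to a nonzero bounded solution of $\tilde V''=i\mu\tilde V$, where $\mu=\lim g(y_*)/(g_1y_*)>0$. Its domain is either $\mathbb R$, or a half-line $(-\infty,T]$ with $\tilde V(T)=0$. No such solution exists, since $\operatorname{Re}\sqrt{i\mu}\ne0$.

This proves (4.2).

**Step 2: the region $y\ge\delta$.** Put $\hat X=X+i\nu\mathsf PV'/\gamma$. Solve the second equation of (2.2) for the term $\gamma V$, and substitute in the first. The terms in $V''$ cancel, leaving

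$$\hat X'=\mathsf L_\gamma X+i\nu(\mathsf P/\gamma)'V'+i\nu\mathsf P\mathcal R_2/\gamma+\nu\mathcal R_1 .$$

By (4.1) and (4.2), $\nu(|X|+|V|+|V'|)\le C\delta^{3/2}y^{1/2-s}$. Consequently

$$|\hat X-X|\le C\delta^{3/2}y^{-1/2-s},\tag{4.3}$$

and

$$G:=\hat X'-\mathsf L_g\hat X=g_1\delta c\Big(\frac{\mathsf M}{g\gamma}+\frac{\mathsf E}r\Big)X+O(\delta^{3/2}y^{-3/2-s})=O(\delta y^{-1-s}).\tag{4.4}$$

Write $\hat X=a(y)\Phi+\beta(y)X_-$. Variation of constants and (2.5) give

$$a'=\frac{N_1\det(G,X_-)}{(1-2s)g}=O(\delta y^{-2}),\qquad
\beta'=\frac{N_1\det(\Phi,G)}{(1-2s)g}=O(\delta y^{-1-2s}).$$

At $y=d$, the first components of $X$ and $\Phi$ both vanish. So (4.3) gives $\beta(d)=O(\delta^{3/2})$. Also $a(d)=O(1)$. In case (I), integration gives

$$|a(y)-a(d)|\le C\delta/y,\qquad|\beta(y)|\le C\delta y^{-2s}.\tag{4.5}$$

In case (II) the bound on $\beta'$ must be improved. Here $X$, the first component of $\Phi$ and the second row of $\mathsf M$ are all $O(y)$. The second component of $\Phi$ is $O(y^2+\delta)$. Hence $\det(\Phi,\mathsf MX)=O(y^3+\delta y)$, and (4.4) gives

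$$|\beta'|\le C\delta\,(1+\delta^{1/2}y^{-3/2}).\tag{4.6}$$

Thus (4.5) holds in case (II) too. Combining (4.3) and (4.5), we obtain in both cases

$$|X-a(d)\Phi|\le C\delta y^{-s}\qquad(\delta\le y\le d).\tag{4.7}$$

**Step 3: the limit at the wall.** Take any sequence of normalised solutions with $\nu\to0$. Pass to a subsequence along which $c$ converges and $a(d)\to\ell$. By (2.2), (4.1) and (4.2), we may also assume that

$$\delta^{s-1}X(\delta Y)\to\mathcal X(Y),\qquad\delta^sV(\delta Y)\to\mathcal V(Y)\qquad\text{in }C^1_{\rm loc}[0,\infty).$$

With $\mathsf P$ and $\mathsf C$ evaluated at the wall, the limits satisfy

$$\mathcal X'=\mathsf P\mathcal V,\qquad\mathcal V''=i(Y-c)\mathcal V-i\mathsf C\mathcal X/g_1,\qquad\mathcal V(0)=0.$$

Hence

$$\mathcal X'''=i(Y-c)\mathcal X'-i\mathsf S\mathcal X,\qquad\mathcal X'(0)=0.$$

By (4.2), $\mathcal X'$ is bounded and $\mathcal X''$ grows at most polynomially.

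Write $\mathcal X=f_+e_++f_-e_-$. Then $f_+$ and $f_-$ solve the problem of Lemma 4, with $\alpha=1-s$ and $\alpha=s$ respectively. We claim that, as $Y\to\infty$,

$$f_+/Y^{1-s}\to\ell,\qquad f_-/Y^s\to(\lambda+bc)\ell.\tag{4.8}$$

Indeed, $\delta^{s-1}\Phi(\delta Y)\to Y^{1-s}e_++\lambda Y^se_-$. So (4.7) gives

$$\mathcal X=\ell\,(Y^{1-s}e_++\lambda Y^se_-)+O(Y^{-s})\qquad(Y\ge1).$$

This proves the first limit in (4.8), and in case (I) the second as well.

In case (II), (4.7) shows that $X\to\ell X_+$ pointwise on $(0,d]$. By (4.4), the function $-\beta'/\delta$ converges pointwise to $c\ell N_1g_1$ times the integrand of (2.4). By (4.6), it is uniformly bounded on $[\delta^{1/3},d]$, and its integral over $[\delta Y,\delta^{1/3}]$ is $O(\delta^{1/3}+Y^{-1/2})$. Dominated convergence and $\beta(d)=O(\delta^{3/2})$ yield

$$\beta(\delta Y)/\delta=bc\ell+O(Y^{-1/2})+o(1).$$

Now take the $e_-$ component of $\hat X=a\Phi+\beta X_-$ at $y=\delta Y$, and divide by $\delta$. By (4.3) and (4.5), the limit is

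$$f_-(Y)=(\lambda+bc)\ell+O(Y^{-1/2}).$$

This completes the proof of (4.8).

**Step 4: $\ell\neq0$.** Suppose $\ell=0$. Then (4.8) and Lemma 4 give $\mathcal X\equiv0$. Thus $|X|/\langle y\rangle^{1-s}\to0$ uniformly on $[0,\delta Y]$, for each fixed $Y$. On $[\delta Y,d]$, (4.7) bounds the same quotient by $o(1)+C/Y$. For large $Y$ this contradicts (4.1).

Write $X(0)=x_+e_++x_-e_-$. Lemma 4 and (4.8) now give

$$\delta^{s-1}x_+\to\ell F_{1-s}(c)\ne0,\qquad \frac{x_-}{x_+}\to\frac{\lambda+bc}{\mathcal F_s(c)}.\tag{4.9}$$

**Step 5: the eigenvalue.** The sequence in Step 3 was arbitrary. Therefore, for all small $\nu$ and all $c\in\mathbb D$, no nonzero element of $\mathcal N(\nu,c)$ has $x_+=0$. The five boundary conditions and the condition $x_+=1$ thus determine a unique solution of (2.2). By Cramer's rule it is holomorphic in $c$.

For this solution, (4.9) shows that

$$\psi(0)=1+x_-\longrightarrow\frac{\mathcal F_s(c)+bc+\lambda}{\mathcal F_s(c)}\qquad\text{uniformly on }\mathbb D .$$

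By Lemma 5, the limit vanishes at $c_0$ and is not identically zero. Hurwitz's theorem gives $c_\nu\to c_0$ with $\psi(0)=0$, which is the sixth boundary condition.

The velocity of this solution is nonzero. Otherwise (2.1) would give $p=0$, contradicting $x_+=1$. This proves Theorem 3. ∎

## 5. Proof of Theorem 1

First let $\varepsilon=0$. Choose the unit of time so that

$$\Omega=1+\frac B{r^2},\qquad B=\frac{\rho-1}{1-\rho\eta^2}\ge-1,\qquad Z=2.$$

Take $m=-\operatorname{sgn}B$, and put $\tau=1-r^{-2}$. Then $g=|B|\tau$, so (2.3) holds, and

$$J=(1+B)k^2/B^2 .$$

The first row of $X'=\mathsf L_gX$ gives $p=(mZ\psi-rg\psi')/N$. Substituting in the second row gives the Howard–Gupta equation [9]:

$$\Big(\frac{r\psi'}N\Big)'+\Big(\frac{Q_2}{g^2}+\frac{Q_1}g-\frac1r\Big)\psi=0,\qquad
Q_2=\frac{2k^2r\Omega Z}N,\quad Q_1=\frac{2mk^2rZ}{N^2}.\tag{5.1}$$

**A zero of $\psi_+$ forces a sign change of $D$.** Suppose that for some $k_1>0$ with $J(k_1)<1/4$, the function $\psi_+$ has a zero in $(1,R)$.

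Define the Prüfer angle by $\tan\phi=N\psi_+/(r\psi_+')$, with $\phi\to0$ as $r\to1$. It is continuous in $k\in[0,k_1]$. As a function of $r$, it crosses multiples of $\pi$ only upwards.

At $k=0$ we have $\psi_+=(r-1/r)/2$, so $\phi(R)\in(0,\pi)$. At $k=k_1$ we have $\phi(R)>\pi$. Hence there are $0<k_-<k_+\le k_1$ with

$$D(k_-)>0>D(k_+).\tag{5.2}$$

Since $D$ is analytic, it changes sign at some $k_0\in(k_-,k_+)$.

**An oscillation estimate.** The function $\chi=(r/N)^{1/2}\psi$ satisfies $\chi''+q\chi=0$. With $x=kr/|B|$ we have $N=1+B^2x^2$. Putting $n=1-1/N\in[0,1)$, we find

$$r^2q=\frac{4x^2\Omega}{\tau^2}-\frac{4Bx^2}{N\tau}-N-\Big(3n^2-2n-\frac14\Big).$$

Since $\Omega\ge\tau\ge\tau^2$, it follows that

$$r^2q\ge(4-B^2)x^2-\frac74-\frac{4\max(B,0)\,x^2}{(1+B^2x^2)\,\tau}.\tag{5.3}$$

**Case (a).** Here $B>-1$, $B\neq0$, $R>144$, and

$$2-B=\frac{3-\rho-2\rho\eta^2}{1-\rho\eta^2}\ge(250^2-6)\eta^2 .$$

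Put $K=8.2\,\eta$ and $k_1=K|B|/\sqrt{4-B^2}$. Since $(1+B)/(2+B)\le3/4$,

$$J(k_1)=\frac{(1+B)K^2}{4-B^2}\le\frac34\cdot\frac{8.2^2}{250^2-6}<\frac1{1230}.$$

Take $k=k_1$. Consider the interval on which $\xi:=Kr=\sqrt{4-B^2}\,x$ runs from $4$ to $8.2$. It ends at $r=R$, and $\tau>0.999$ on it.

If $B\ge1$, the last term of (5.3) is at most $4/\tau$ in modulus. If $0<B<1$, it is at most $2x/\tau\le2\xi/(\sqrt3\,\tau)$. If $B<0$, it vanishes. In every case it is at most $1.2\,\xi$. Therefore

$$q\ge K^2\Big(1-\frac{1.2}\xi-\frac{7}{4\xi^2}\Big)\ge0.59\,K^2 .$$

Since $\pi/\sqrt{0.59}<4.2$, Sturm's comparison theorem gives a zero of $\psi_+$ inside the interval. So (5.2) holds, with $0<J<1/1230$ on $[k_-,k_+]$. Theorem 3(I) applies.

**Case (b) with $\rho=0$.** Now $B=-1$, $m=1$, and $J=0$ for every $k$. By (5.3), $q\ge3k^2-7/4$ on $(1,R)$. Whatever the value of $R$, the function $\psi_+$ therefore has a zero in $(1,R)$ once $k$ is large. So (5.2) holds.

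It remains to show that $b<1$ at every positive zero of $D$. Write $X_+=(\psi,p)^T$. The inviscid equation gives

$$\Big(\frac{\mathsf M}{g^2}+\frac{\mathsf E}r\Big)X_+=\frac{X_+'}g+\frac{2}r\mathsf EX_+ .$$

Put $j=r\psi'/N$. Then $p=mZ\psi/N-gj$ and $(mZ/N)'=-Q_1$. Using (5.1), the integrand of (2.4) equals

$$\frac{\psi'p-p'\psi}{g^2}-\frac{2\psi^2}{rg}
=-\Big(\frac{j\psi}g\Big)'-\Big(\frac{2Q_2}{g^3}+\frac{Q_1}{g^2}\Big)\psi^2 .$$

The function $j\psi/g$ vanishes at $r=R$ and tends to $1/(N_1g_1)$ as $r\to1$. Since $Q_1,Q_2>0$ on $(1,R)$,

$$b=1-N_1g_1\int_1^R\Big(\frac{2Q_2}{g^3}+\frac{Q_1}{g^2}\Big)\psi^2\,dr<1.$$

Theorem 3(II) applies.

**Case (b) with small $\rho>0$.** Keep the interval $[k_-,k_+]$ found for $\rho=0$. For small $\rho$, (5.2) persists by continuity, and $0<J<1/1230$ on this interval. Theorem 3(I) applies.

**Through-flow.** Conditions (2.3) and (5.2) persist on $[k_-,k_+]$ for small $|\varepsilon|$. If $\rho>0$, so do the inequalities $0<J<1/1210$.

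If $\rho=0$, then $b$ is continuous in $(k,\varepsilon)$. As $\varepsilon\to0$, the zeros of $D$ in $[k_-,k_+]$ accumulate only at its zeros for $\varepsilon=0$. Hence $b<1$ at all of them when $|\varepsilon|$ is small.

In every case Theorem 3 gives the conclusion of Theorem 1, with $\sigma_0=g_1^{2/3}\operatorname{Im}c_0$. ∎

*Remark.* The constant $250$ comes from the crude estimates in Lemma 5 and above. For stratified plane Poiseuille flow, Gage and Reid [6] computed that Tollmien–Schlichting waves survive up to a Richardson number near $0.055$. This suggests that the quasi-Keplerian instability extends to $\eta$ of order $0.1$. We do not prove this.

## 6. Proof of Corollary 2

Part (i) follows from the principle of linearised instability: a steady Navier–Stokes flow whose linearisation has a growing eigenmode is Lyapunov unstable. See [8, Theorem 5.1.3], applied in a fractional power space of the Stokes operator on the periodic cell.

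For (ii) we use the degree-theoretic Hopf bifurcation theorem [10], in the following form.

> Let the circle act isometrically on a Hilbert space. Let $\mathcal K(\mu,\mathbf u)=\mathcal K_\mu\mathbf u+o(\|\mathbf u\|)$ be a compact equivariant $C^1$ map, with $\mu\in\mathbb R^2$. Suppose that $I-\mathcal K_\mu$ is invertible in a punctured neighbourhood of $\mu_*$, and that at $\mu_*$ it is invertible on the fixed subspace. Suppose that on some Fourier mode the Lyapunov–Schmidt determinant of $I-\mathcal K_\mu$ has nonzero winding number about $\mu_*$. Then nonzero solutions of $\mathbf u=\mathcal K(\mu,\mathbf u)$ accumulate at $(\mu_*,0)$.

Consider the divergence-free $H^1$ fields that vanish on the walls and whose cylindrical components depend only on $r$ and $\varphi=m\theta+kz\in\mathbb R/2\pi\mathbb Z$. Let $\mathcal A$ be the Stokes operator and $\mathbb P$ the Leray projection. The helical waves in (ii) are the solutions of

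$$\mathbf u=(\nu\mathcal A)^{-1}\mathbb P\big[\omega\partial_\varphi\mathbf u-U\cdot\nabla\mathbf u-\mathbf u\cdot\nabla U-\mathbf u\cdot\nabla\mathbf u\big].$$

The right side is smooth, compact and equivariant under shifts of $\varphi$, with parameter $\mu=(\nu,\omega)$.

A field independent of $\varphi$ has no radial component, and its other components then solve homogeneous diffusion equations. So the linearisation is invertible on the fixed subspace. On the Fourier mode $n\ge1$, it fails to be invertible exactly when $n\omega$ is an eigenvalue of (2.1) with wavenumbers $(nm,nk)$.

**Neutral points are isolated.** Allow complex $\nu$ with $\operatorname{Re}\nu>0$. Let $\omega$ be an eigenvalue for $(nm,nk)$ with eigenfunction $\mathbf u$, and put $\Lambda=\|\nabla\mathbf u\|^2/\|\mathbf u\|^2\ge n^2k^2$. The energy identity gives

$$|\operatorname{Im}\omega+\Lambda\operatorname{Re}\nu|\le C,\qquad|\omega+i\nu\Lambda|\le C_n,\tag{6.1}$$

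where $C$ does not depend on $n$.

Let $\Sigma_n$ be the set of pairs $(\nu,\omega)$ such that $\omega$ is an eigenvalue for $\nu$ and $\bar\omega$ is an eigenvalue for $\bar\nu$. This is a complex analytic set, and it contains all real neutral points. On it, (6.1) gives $|\operatorname{Im}\omega|\le C$ and

$$n^2k^2\operatorname{Re}\nu\le\Lambda\operatorname{Re}\nu\le2C.$$

So $\omega$ is locally bounded in terms of $\nu$, and the projection of $\Sigma_n$ to the half-plane $\operatorname{Re}\nu>0$ is proper. By the proper mapping theorem its image is analytic. The image omits all large real $\nu$, so it is discrete.

For each $\nu$ the spectrum is discrete. It follows that there are only finitely many real neutral points $(n,\nu,\omega)$ with $\nu\ge\nu_1$.

**A nonzero crossing number.** For $n=1$, count the eigenvalues with $\operatorname{Im}\omega>0$, with multiplicity. The count is positive for $\nu$ near $\nu_1$. By (6.1) these eigenvalues stay bounded, and there are none for large $\nu$.

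Hence at some neutral point $(\nu_*,\omega_*)$ with $\nu_*>\nu_1$, the net number of eigenvalues crossing the real axis is nonzero. By the argument principle this number is, up to sign, the winding number in the bifurcation theorem. This proves the existence of the helical waves.

**Torque.** Let $\varepsilon=0$. A helical wave has constant energy and angular momentum. The torques on the two cylinders are therefore opposite, and $\Omega_1-\Omega_2$ times the inner torque equals the viscous dissipation. Since $\Delta U=0$, Couette flow is the unique minimiser of the dissipation among divergence-free fields with its boundary values. So the wave carries a torque of strictly larger magnitude. ∎

## References

1. D. Bian, E. Grenier, G. Iooss, Z. Yang, *Couette–Taylor instabilities in the small-gap regime*, arXiv:2601.14806.
2. E. Bocchi, F. Gazzola, A. Hidalgo-Torné, *On spiral steady flows for the Couette–Taylor problem*, arXiv:2603.05401.
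3. K. Deguchi, *Linear instability in Rayleigh-stable Taylor–Couette flow*, Phys. Rev. E 95 (2017), 021102(R).
4. K. Deguchi, M. Dong, *Instability in centrifugally stable shear flows*, J. Fluid Mech. 1006 (2025), A13.
5. P. G. Drazin, W. H. Reid, *Hydrodynamic Stability*, Cambridge University Press, 1981.
6. K. S. Gage, W. H. Reid, *The stability of thermally stratified plane Poiseuille flow*, J. Fluid Mech. 33 (1968), 21–32.
7. E. Grenier, Y. Guo, T. Nguyen, *Spectral instability of general symmetric shear flows in a two-dimensional channel*, Adv. Math. 292 (2016), 52–110.
8. D. Henry, *Geometric Theory of Semilinear Parabolic Equations*, Lecture Notes in Math. 840, Springer, 1981.
9. L. N. Howard, A. S. Gupta, *On the hydrodynamic and hydromagnetic stability of swirling flows*, J. Fluid Mech. 14 (1962), 463–476.
10. J. Ize, I. Massabò, A. Vignoli, *Degree theory for equivariant maps, the general $S^1$-action*, Mem. Amer. Math. Soc. 100 (1992), no. 481. See also J. Ize, A. Vignoli, *Equivariant Degree Theory*, de Gruyter, 2003.
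11. H. Ji, J. Goodman, *Taylor–Couette flow for astrophysical purposes*, Phil. Trans. R. Soc. A 381 (2023); arXiv:2212.08741.
12. D. Koppel, *On the stability of flow of a thermally stratified fluid under the action of gravity*, J. Math. Phys. 5 (1964), 963–982.
13. H. Li, Y. Wang, Z. Zhang, *Neutral curves and traveling waves in plane Poiseuille flow*, arXiv:2607.21265.
14. T. Ma, S. Wang, *Boundary-layer and interior separations in the Taylor–Couette–Poiseuille flow*, arXiv:math-ph/0701073.
15. J. L. Synge, *On the stability of a viscous liquid between rotating coaxial cylinders*, Proc. R. Soc. A 167 (1938), 250–256.
16. W. Velte, *Stabilität und Verzweigung stationärer Lösungen der Navier–Stokesschen Gleichungen beim Taylorproblem*, Arch. Rational Mech. Anal. 22 (1966), 1–14.
17. D. Wan, R. Bose, M. Zhang, X. Zhu, *Linear instability in thermally stratified quasi-Keplerian flows*, J. Fluid Mech. (2024); arXiv:2410.04913.
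18. V. I. Yudovich, *Secondary flows and fluid instability between rotating cylinders*, J. Appl. Math. Mech. 30 (1966), 822–833.
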